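\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\spoint}{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} }
\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsubsection}{\bf\thesubsubsection. #1} }
\newtheorem*{nthm}{Theorem}
\newtheorem*{nlem}{Lemma}
\newtheorem*{nprop}{Proposition}
\theoremstyle{definition}
\newtheorem*{ndef}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\hG}{\widehat G}
\newcommand{\hA}{\widehat A}
\newcommand{\hK}{\widehat K}
\newcommand{\dd}{\mathbf D}
\newcommand{\cc}{\mathbf c}
\newcommand{\hv}{h^\vee}
\newcommand{\bs}{\backslash}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Negative Eisenstein series on loop groups]{Negative Eisenstein series on loop groups and the failure of their functional equation}
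\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the negative cuspidal Eisenstein series on simply-laced loop groups over $\Q$, for large real values of the spectral parameter, and show that its constant term is an infinite product of adjoint $L$-functions and zeta functions. In the framework of Braverman and Kazhdan, this series was expected to be a multiple of the entire Eisenstein series of Garland, Miller, and Patnaik. We prove that this functional equation is false for every generic cusp form. It holds modulo a cuspidal function on the loop group, and that function has a nonzero generic Whittaker coefficient.
\end{abstract}

\maketitle

\section{Introduction}

\spoint
A principal reason to study Eisenstein series on loop groups is the hope of extending the Langlands-Shahidi method to new $L$-functions, such as the adjoint $L$-function of $E_8$. Let $\phi$ be a spherical cusp form on a Chevalley group $G$. The loop group of $G$ has two non-conjugate parabolic subgroups with Levi factor $G$, up to the center: the group $P$ of loops in $t$ and the group $P^-$ of loops in $t^{-1}$. Garland, Miller, and Patnaik \cite{GMP} proved that the Eisenstein series $E_{\phi,\nu}$ induced from $P$ converges for all complex $\nu$. Convergence results for other Kac-Moody groups followed in \cite{CGLLM,CLL}. However, the constant term of $E_{\phi,\nu}$ contains no $L$-functions \cite{Sh,Ga11}.

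Braverman and Kazhdan \cite{BK} proposed to use instead a \emph{negative} Eisenstein series $E^-_{\phi,\nu}$, induced from $P^-$. Their program, as described in \cite[\S1.3]{GMP}, has four parts. One must define $E^-_{\phi,\nu}$, whose naive definition diverges. One must find the $L$-functions in its constant term. One should then prove a functional equation
\begin{equation}\label{expected}
E_{\phi,\nu}\ =\ \Xi(\nu,\phi)\,E^-_{\phi,\nu}\,,
\end{equation}
with $\Xi$ built from $L$-functions. Finally one should continue $E^-_{\phi,\nu}$ in $\nu$. Over number fields all four were left open in \cite{GMP}, the first obstacle being the lack of an integration theory at the archimedean place.

\spoint\label{main}
In this paper we carry out the first two parts over $\Q$, for real $\nu$, and we settle the third in the negative.

Let $G$ be simple, simply connected, and simply-laced, with exponents $d_1,\dots,d_\ell$ and Coxeter number $\hv$. Let $\phi\ne0$ be a spherical cusp form on $G(\Z)\bs G(\R)$ which is an eigenfunction of the Laplacian and the Hecke operators. For $s>\hv$ put
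\begin{equation}\label{cdef}
c(s,\phi)\ =\ \prod_{j=1}^\infty\left(\frac{L(js,\phi,\Ad)}{L(js+1,\phi,\Ad)}\ \prod_{i=1}^\ell\frac{\zeta(js+d_i+1)}{\zeta(js+d_i)}\right),
\end{equation}
where the Euler products are over the finite primes. Let $\Gamma$ be the arithmetic loop group, and $X_r$ the loop symmetric space with degree parameter $r$. The central and Levi coordinates on $X_r$ are denoted $y$ and $m$ (see \S\ref{space}).

\begin{nthm}
There is an $s_0=s_0(\phi)$ such that the following hold for all real $s>s_0$, with $\nu=\hv-s$.
\begin{enumerate}
\item[(i)] The regularized series $E^-_{\phi,\nu}$ of \S\ref{function} converges, for every $r>0$, to a locally integrable $\Gamma$-invariant function on $X_r$. It has the same central character $y^\nu$ as $E_{\phi,\nu}$.
\item[(ii)] Its constant term along $P$ is $c(s,\phi)\,y^\nu\phi(m)$. Moreover
\begin{equation}\label{corrected}
E^-_{\phi,\nu}\ =\ c(s,\phi)\,E_{\phi,\nu}\ +\ \Theta_{\phi,\nu}\,,
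\end{equation}
where $\Theta_{\phi,\nu}$ is cuspidal: its constant terms along all proper standard parabolic subgroups vanish.
\item[(iii)] If $\phi$ is generic, then on every $X_r$ with $r>0$ the function $\Theta_{\phi,\nu}$ has a nonzero generic Whittaker coefficient, and $E_{\phi,\nu}$ and $E^-_{\phi,\nu}$ are linearly independent. In particular \eqref{expected} fails for every choice of $\Xi$.
\end{enumerate}
\end{nthm}

\noindent
For example, (i) and (ii) apply to $E_9$ and all spherical cuspidal eigenforms on $E_8$, while (iii) applies to all such forms on $SL_n$, including classical Maass forms.

The failure of \eqref{expected} does not depend on how the series is regularized. In \S\ref{reg} we list three properties of the archimedean inducing function: normalized integrability, equivariance under $P^-$, and the Casimir equation. We construct an object with these properties, and we prove the theorem for \emph{every} object which has them.

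\spoint
The mechanism behind (iii) is the following. A generic Whittaker coefficient of an Eisenstein series comes from the open cell of the flag variety. The flag variety of $P$ has no open cell, so these coefficients vanish for positive series, as observed in \cite{Liu,FKP}. The flag variety of $P^-$ does have one, and the corresponding $p$-adic integrals are nonzero by Patnaik's Casselman-Shalika formula \cite{Pa}. The work lies in making global sense of this over $\Q$.

At the real place we replace the inducing function by a compatible family of measures, obtained from Brownian motion on the loop symmetric space. The description of a Poisson kernel as the limit law of a diffusion on a solvable group is classical (see \cite{Ra,DH}). Related probability measures for loops in compact groups were constructed by other methods by Pickrell \cite{Pi} and Baverez \cite{Ba}. Our measures must be twisted by $\phi$, and this requires a rate of convergence independent of the dimension. At the finite places we use the affine Gindikin-Karpelevich formula \cite{BFK,BGKP,BKP}. Globally, cuspidality shows that only finitely many cells contribute to each Fourier mode, and the Casimir equation makes the sum over the modes converge.

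\spoint
We conclude with some comments on what is not proved here. We work with real $s$ only, and we obtain no new continuation of $L$-functions. By (ii), a continuation of $E^-_{\phi,\nu}$ would still continue $c(s,\phi)$. By (iii), it would have to include a continuation of the cuspidal term $\Theta_{\phi,\nu}$, which \eqref{expected} omits.

It is reported in \cite{GMP} that \eqref{expected} can be proved over function fields. We do not treat that case. On a curve of genus $g$, unramified generic Whittaker coefficients vanish once the degree parameter exceeds $\hv(2g-2)$, so the obstruction in (iii) is absent in that range. Over $\Q$ it is present for all $r$.

\section{Notation}

Part 2A concerns loop groups and part 2B their symmetric spaces. General references are \cite{Ga80}, \cite{Ku}, and \cite[\S2]{BGKP}. Throughout, $C_k$ denotes a quantity bounded by $\exp(C(k+1)^C)$, with $C$ independent of $k$. Its value may change from line to line.

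\vspace{.3cm}
\begin{center}{\bf A. Loop Groups}\end{center}

\spoint
Put $M=G(\R)$, with Iwasawa decomposition $M=NAK$, Lie algebra $\mf g$, and $\mf h=\operatorname{Lie}A$. Normalize the invariant form so that roots have square length $2$, and give $\mf g$ the associated $K$-invariant Euclidean norm. Put $\|m\|=\max\|\Ad m^{\pm1}\|$.

Let $\hG$ be the basic central extension of $G((t))$ by $\mathbb G_m$, defined over $\Z$. When no ring is indicated we mean real points. The simple roots are $a_0=\delta-\theta,a_1,\dots,a_\ell$, where $\theta$ is the highest root of $G$. We write $\chi_\beta(z)$ for the root element of a real root $\beta$, and $SL_2^{(i)}$ for the subgroup attached to $a_i$. Let $\cc$ and $\dd$ be the central element and the degree derivation. Put $\eta(r)=\exp(r\dd)$, which acts on $t^n\mf g$ by $e^{nr}$. The parabolic subgroups
\[
P=\mathbb G_m\times G[[t]]\qquad\text{and}\qquad P^-=\mathbb G_m\times G[t^{-1}]
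\]
have radicals $U_P$ and $U_P^-$, the kernels of evaluation at $t=0$ and $t=\infty$. Put $U=NU_P$, and let $\hA=A\times\R_{>0}$, the second factor being central. The group $\Gamma=\hG(\Z)$ is generated by $U(\Z)$ and the $SL_2^{(i)}(\Z)$, since the ring $\Z((t))$ is Euclidean.

Let $W^P$ be the set of $w$ in the affine Weyl group with $w^{-1}a_i>0$ for $1\le i\le\ell$. We represent Weyl group elements in $\Gamma$. The Bruhat and Birkhoff decompositions read
\begin{equation}\label{birk}
\hG(\Q)\ =\bigsqcup_{w\in W^P}P(\Q)\,w\,U(\Q)\ =\bigsqcup_{w\in W^P}P^-(\Q)\,w\,U(\Q).
\end{equation}

\spoint\label{negl}
The affine Weyl group acts on $\dd+\mf h$ (modulo $\cc$), with strict fundamental domain $\mc A=\{\xi: a_i(\xi)\ge0,\ 0\le i\le\ell\}$. For $\xi\in\mc A$ and an integer $k\geq0$, let $V_{\xi,k}\subset U$ be the closed normal subgroup with roots $\{\beta:\beta(\xi)>k\}$. It is normalized by $SL_2^{(i)}$ if $a_i(\xi)=0$. The groups $V_{\xi,0}$ are the radicals of the proper standard parabolics. The group $V_k=V_{\dd,k}$ is the kernel of reduction modulo $t^{k+1}$, and $V_{k+1}\subset V_{\xi,k}\subset V_{k-1}$ for $k\ge 1$.

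For $w\in W^P$ we have $a_i(w\xi)\ge0$ for $1\le i\le\ell$. Call $w$ \emph{negligible} for $V_{\xi,k}$ if one of these numbers exceeds $k$. In that case $M\cap wV_{\xi,k}w^{-1}$ is a subgroup of $N$ which contains the unipotent radical of a maximal parabolic of $M$. If $w$ is not negligible, its length satisfies $\ell(w)=O(k+1)$. For $k=0$ the only non-negligible case is $w\xi=\dd$, that is, $\xi=\dd$ and $w=1$.

\vspace{.3cm}
\begin{center}{\bf B. The Symmetric Space}\end{center}

\spoint\label{space}
Let $\hK\subset\hG$ be the unitary subgroup, let $X=(\hG\rtimes\eta(\R))/\hK$, and let $o$ be the base point. By the Iwasawa decomposition each $x\in X$ is uniquely
\[
x=u\,m\,y\,\eta(r)\,o,\qquad u\in U_P,\quad m\in M/K,\quad y\in\R_{>0}\ \text{central},\quad r\in\R .
\]
The slices $X_r$ with $r$ fixed are stable under $\hG$. On each manifold $V_k\bs X$ put
\[
dx=du\,dm\,y^{-2\hv}\,d^\times y\,dr,
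\]
where $du$ gives $U_P(\Z)\bs U_P$ volume one. The corresponding measure on $V_{\xi,k}\bs X$ is invariant under $SL_2^{(i)}$ when $a_i(\xi)=0$. Indeed, its density on $\hA$ is $a^{-2\widehat\rho}$, where $\widehat\rho$ is the affine Weyl vector.

A Borel function on $X$ is \emph{cylindrical of depth $k$} if it is left $V_k$-invariant. The group $\hG$ is generated by $P$ and $SL_2^{(0)}$, so it preserves the class of cylindrical functions. Let $\mc C$ be the space of bounded cylindrical functions which vanish unless $(m,y,r)$ lies in a compact set. A \emph{cylindrical measure} is a linear functional on $\mc C$ given at each depth $k$ by a complex Radon measure on $V_k\bs X$ of finite variation over compact sets of $(m,y,r)$.

For $g\in\hG$ we write $g_*f=f'$ if $f(F\circ g)=f'(F)$ whenever $F$ and $F\circ g$ both lie in $\mc C$. These relations can be composed. To treat $g_2g_1$, multiply $F$ by the indicator function of the set where $g_2^{-1}x$ has $(m,y)$ in a large ball, and let the ball grow. All depths remain bounded, so dominated convergence applies.

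\spoint\label{casimir}
Let $\{e_j\}$ be an orthonormal basis of $\mf g$, and $\Omega_M$ the Laplacian of $M/K$. On smooth cylindrical functions the Casimir operator is
\begin{equation}\label{Omega}
\Omega\ =\ \Omega_M+2(y\partial_y-\hv)\,\partial_r+2\sum_{n\ge1}\sum_j(t^ne_j)^2 .
\end{equation}
Here $t^ne_j$ acts by right differentiation on $P\rtimes\eta(\R)$, so the sum is finite at each depth. The operator $\Omega$ is formally self-adjoint for $dx$ and commutes with $P$.

It also commutes with $SL_2^{(0)}$, and hence with $\hG$. In the coordinates $U\hA\eta(\R)$ it equals $\sum h_ih^i-2\widehat\rho+2\sum_{\beta>0}e_\beta^2$, where $h_i,h^i$ are dual bases of the extended Cartan subalgebra and the $e_\beta$ are an orthonormal basis of root vectors. Regroup this according to the parabolic attached to $a_0$. One gets the Casimir of its Levi factor, a vector field central in that factor, and twice the sum of squares of an orthonormal basis of its nilradical. The last sum is invariant under $\hK\cap SL_2^{(0)}$.

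\spoint\label{positive}
A character $\psi$ of $U(\Z)\bs U$ is \emph{generic} if $\psi(\chi_{a_i}(z))=e^{2\pi\sqrt{-1}\,n_iz}$ with $n_i\neq0$ for $0\le i\le\ell$. The \emph{$\psi$-coefficient} of a function $E$ is $\int_{U(\Z)\bs U}E(ux)\overline\psi(u)\,du$. The form $\phi$ is \emph{generic} if
\[
W_\phi(m)=\int_{N(\Z)\bs N}\phi(nm)\,\overline\psi(n)\,dn
\]
is not identically zero for some generic $\psi$. By the main theorem of \cite{GMP}, the series
\[
E_{\phi,\nu}(x)=\sum_{\gamma\in P(\Z)\bs\Gamma}y(\gamma x)^\nu\,\phi(m(\gamma x))
\]
converges absolutely on $X_r$ for all $\nu$ and all $r>0$, uniformly along $U(\Z)\bs U$. The next lemma is essentially known \cite{Sh,Ga11,Liu,FKP}.

\begin{nlem}
The constant term of $E_{\phi,\nu}$ along $V_{\xi,0}$ is $y^\nu\phi(m)$ if $\xi=\dd$, and zero otherwise. Its generic $\psi$-coefficients vanish.
\end{nlem}

\begin{proof}
Unfold the integral over $V=V_{\xi,0}$, or $V=U$, along the first decomposition in \eqref{birk}. Each term from the cell of $w$ has an inner integral over a compact quotient of $P\cap wVw^{-1}$. For the constant term, this vanishes by cuspidality when $w$ is negligible. For the $\psi$-coefficient, note that $\delta$ is a positive combination of the roots $wa_i$, so one of them is a root of $U_P$. The function $y^\nu\phi(m)$ is invariant under that root group, while the character is nontrivial on it.
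\end{proof}

\section{The archimedean inducing function}

\spoint\label{reg}
Fix $\lambda\ge0$ and $s>0$. Let $\mc E_\lambda$ be the space of bounded functions $\varphi$ on $M/K$ with $\Omega_M\varphi=-\lambda\varphi$, normed by the supremum. The group $P^-$ acts on $\mc E_\lambda$ by
\[
(u^-mz)\cdot\varphi\ =\ |z|^{\hv+s}\,\varphi(m^{-1}\,\cdot\,),\qquad u^-\in U_P^-,\ m\in M,\ z\in\R^* .
\]
Suppose given linear, $K$-equivariant maps $\varphi\mapsto\mu_\varphi$ from $\mc E_\lambda$ to finite complex measures on $U_P/V_k$, compatible as $k$ varies. For $F\in\mc C$ put $F^\flat(x)=\int_0^\infty F(yx)\,y^{-\hv-s}d^\times y$ and
\begin{equation}\label{fdef}
f_{\varphi,r}(F)=\int_M\int F^\flat(m\,\eta(r)\,u\,o)\ \mu_{\varphi(m\,\cdot)}(du)\,dm,\qquad f_\varphi=\int_\R f_{\varphi,r}\,dr .
\end{equation}

\begin{ndef}
Such a family is a \emph{regularization} if it has the following properties.
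\begin{enumerate}
\item[(R1)] The measure $\mu_\varphi$ has total mass $\varphi(1)$, and variation at most $C_k\|\varphi\|$ at depth $k$. Its value on each Borel set is continuous under bounded pointwise convergence of sequences in $\mc E_\lambda$.
\item[(R2)] $p_*f_\varphi=f_{p\cdot\varphi}$ for all $p\in P^-$.
\item[(R3)] $f_\varphi((\Omega+\lambda)F)=0$ for all $F\in C_c^\infty(V\bs X)$ and all closed subgroups $V$ with $V_k\subset V\subset U_P$ for some $k$.
\end{enumerate}
\end{ndef}

\noindent
In finite dimensions, these are properties of the spherical function induced from $\varphi$ on the opposite parabolic, multiplied by $dx$ and divided by its intertwining integral. Note that $f_\varphi/dx$ is homogeneous of degree $\nu=\hv-s$ in $y$.

\begin{nthm}
There is an $s_1=s_1(G)$ such that a regularization exists for every $s>\max(s_1,4\lambda)$.
\end{nthm}

\spoint
The proof occupies the rest of this section. Let $Z_a$ be an orthonormal basis of the orthogonal complement of $\operatorname{Lie}K$ in $\mf g$, and let $b_a,b_{n,j}$ be independent standard Brownian motions. Solve the Stratonovich equations
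\begin{align*}
dm_\tau&=m_\tau\circ s^{-1/2}\sum_a Z_a\,db_a,\\
du^\pm_\tau&=u^\pm_\tau\circ(2/s)^{1/2}\sum_{n,j}e^{\pm n\tau}\Ad(m_\tau)(t^ne_j)\,db_{n,j},
\end{align*}
starting at the identity, the second in each quotient $U_P/V_k$. Then $g^\pm_\tau=u^\pm_\tau m_\tau\eta(\pm\tau)$ are left-invariant diffusions which differ only in the sign of their drift. Hence $(g_T^-)^{-1}$ has the same law as $g_T^+$. By \eqref{Omega}, the generator of $g^+$ on functions homogeneous of degree $\hv+s$ in $y$ is $\Omega/2s$. For such functions put
\[
\mc P_TF(p\,o)=\EE\,F(p\,g_T^+\,o),\qquad p\in P\rtimes\eta(\R).
\]
Define measures
\begin{equation}\label{muT}
\mu^T_\varphi(\mc B)\ =\ e^{\lambda T/2s}\ \EE\big[\varphi(m_T)\,;\ (u_T^-)^{-1}\in\mc B\big],
\end{equation}
and define $f^T_{\varphi,r}$ from them as in \eqref{fdef}. Writing $(u_T^-)^{-1}=m_T\eta(-T)(g_T^-)^{-1}$ and changing variables in $m$, we find
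\begin{equation}\label{forward}
f^T_{\varphi,r}(F)\ =\ e^{\lambda T/2s}\int_M\varphi(m)\ \mc P_TF^\flat(m\,\eta(r-T)\,o)\,dm .
\end{equation}

Fix $0<\epsilon\le\frac14$ such that $\{m:\|m\|\le e^{\epsilon T}\}$ has volume $O(e^{T/4})$. The variables $\omega_j=\sup_{j-1\le\tau\le j}\log\|m_{j-1}^{-1}m_\tau\|$ are independent and identically distributed. The usual moment bounds for linear stochastic equations give $\EE\,e^{\omega_1/\epsilon}\to1$ as $s\to\infty$. Choose $s_1$ so that
\begin{equation}\label{moment}
\EE\,e^{\omega_1/\epsilon}\le e^{1/4}\qquad\text{for } s>s_1 .
\end{equation}

\tpoint{Step 1: Convergence as $T\to\infty$.}
We show that at depth $k$
\begin{equation}\label{cauchy}
\|\mu_\varphi^{T'}-\mu_\varphi^T\|\ \le\ C_k\,\|\varphi\|\,e^{\lambda T/2s}\,e^{-T/8}\qquad(2\le T\le T'\le T+1).
\end{equation}
It is essential that the exponent does not depend on $k$. Since $e^{\lambda\tau/2s}\varphi(m_\tau)$ is a martingale, we may replace $e^{\lambda T/2s}\varphi(m_T)$ in \eqref{muT} by its value at $T'$. Let $d$ be the distance in variation between the laws of $u_T^-$ and $u_{T'}^-$, conditioned on the entire path $(m_\tau)$. It suffices to show that $\EE\,d\le C_ke^{-T/8}$.

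Let $J\ge0$ be the first index $j$ at which $\omega_1+\dots+\omega_j-j/2$ is maximal. By \eqref{moment} and Markov's inequality,
\[
\PP(J>T/2)\le\sum_{j>T/2}\PP(\omega_1+\dots+\omega_j\ge j/2)=O(e^{-T/8}).
\]
Maximality gives $\|m_J^{-1}m_{J+\tau}\|\le e^{(\tau+1)/2}$ for all $\tau\geq0$.

Now condition on a path with $J\le T/2$. Let $\sigma_\tau$ be the operator on $\mf u=\bigoplus_{n=1}^kt^n\mf g$ which acts on $t^n\mf g$ by $(2/s)^{1/2}e^{-n\tau}\Ad(m_J^{-1}m_{J+\tau})$. Then
\[
\|\sigma_\tau\|\le Ce^{-\tau/2}\quad(\tau\ge0),\qquad\|\sigma_\tau^{-1}\|\le Ce^k\quad(0\le\tau\le1).
\]
Let $u[\tau_1,\tau_2]=u_{\tau_1}^{-1}u_{\tau_2}$ be the increments of the solution of $du=u\circ\sigma_\tau db$, where $b$ is standard Brownian motion in $\mf u$. Increments over disjoint intervals are independent. Remove the independent left factor $u_J^-$ and conjugate by $(m_J\eta(-J))^{-1}$. This shows that $d$ is at most the distance between the laws of $u[0,S]$ and $u[0,S']$, where $S=T-J\ge T/2$ and $S'=T'-J$.

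By nilpotency, $\log u[\tau_1,\tau_2]$ and $\Ad u[\tau_1,\tau_2]^{\pm1}-1$ are linear combinations of iterated integrals of $\sigma\,db$ of orders between $1$ and $k$. The number of terms and their coefficients are at most $C_k$. Hence both have $L^2$-norm at most $C_ke^{-\tau_1/2}$.

We claim that for $Y\in\mf u$ the laws of $u[0,1]e^Y$ and $u[0,1]$ are at distance at most $C_k\|Y\|$. The process $v_\tau=u[1-\tau,1]^{-1}$ solves $dv=v\circ\sigma_{1-\tau}d\tilde b$ for a Brownian motion $\tilde b$. The process $e^{-\tau Y}v_\tau$ solves the same equation after adding to $d\tilde b$ the adapted drift $-\sigma_{1-\tau}^{-1}\Ad(v_\tau^{-1})Y\,d\tau$. The entropy of the law of the shifted motion relative to Wiener measure is at most half the expected square integral of the drift (F\"ollmer's inequality, see \cite{Le}). This is at most $C_k\|Y\|^2$, and the claim follows from Pinsker's inequality.

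Finally $u[0,S']=u[0,1]\,e^Y\,u[1,S]$, where $Y=\Ad(u[1,S])\log u[S,S']$. Conditioning on $u[1,S]$ and $u[S,S']$ gives $d\le C_k\,\EE\|Y\|\le C_ke^{-T/4}$. This proves \eqref{cauchy}.

Since $s>4\lambda$, the limit $\mu_\varphi=\lim\mu_\varphi^T$ exists in variation at each depth, uniformly for $\|\varphi\|\le1$, and its variation is at most $C_k\|\varphi\|$. The $K$-equivariance and the rest of (R1) hold for each $\mu^T_\varphi$ and pass to the limit.

\tpoint{Step 2: The Casimir equation.}
Let $F$ be as in (R3). Its right derivatives are bounded. For fixed $r_0$, formula \eqref{forward} and It\^o's formula give
\[
2s\,\frac{d}{dr}\,f^{\,r-r_0}_{\varphi,r}(F)=f^{\,r-r_0}_{\varphi,r}\big((\Omega+\lambda)F\big).
\]
Take $r_0$ below the support of $F$, integrate in $r$, and let $r_0\to-\infty$. This gives (R3).

\tpoint{Step 3: Equivariance.}
First we show that $\mc P_T$ commutes with $\hG$ on nonnegative cylindrical functions homogeneous of degree $\hv+s$. For $P$ this is clear. Take $\xi$ with $a_0(\xi)=0$, and let $F\geq 0$ be smooth on $V_{\xi,k}\bs X$ with compact support modulo the center. By It\^o's formula and Fatou's lemma, $\mc P_TF$ is the smallest nonnegative homogeneous solution of $2s\,\partial_T=\Omega$ with initial value $F$. By \S\ref{casimir}, this description is preserved by $SL_2^{(0)}$. The monotone class theorem extends the commutation to Borel functions, and $P$ and $SL_2^{(0)}$ generate $\hG$.

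Property (R2) is immediate for $M$ and the center. The remaining generators of $P^-$ are the elements $p=\chi_{\alpha-j\delta}(z)$, with $\alpha$ a root of $G$ and $j\ge1$. Let $F$ and $F\circ p$ lie in $\mc C$, and put $x_m=m\eta(r-T)o$. By \eqref{forward} and the commutation just proved,
\begin{equation}\label{diff}
f^T_{\varphi,r}(F\circ p)-f^T_{\varphi,r}(F)=e^{\lambda T/2s}\int_M\varphi(m)\big[\mc P_TF^\flat(px_m)-\mc P_TF^\flat(x_m)\big]dm .
\end{equation}
Both terms in brackets are bounded by a constant times the probability that $mm_T$ lies in a fixed compact set. So the part of the integral with $\|m\|>e^{\epsilon T}$ is $O(\PP(\|m_T\|>C^{-1}e^{\epsilon T}))$. By \eqref{moment} this is $O(e^{-3T/4})$.

Suppose $\|m\|\le e^{\epsilon T}$. As $G$ is simply-laced, the Iwasawa decomposition shows that $\Ad(m^{-1})e_\alpha$ is a multiple of $\Ad(\kappa)e_\theta$ for some $\kappa\in K$. Thus
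\[
px_m=m\,\eta(r-T)\,\kappa\,\chi_{\theta-j\delta}(z')\,o,\qquad z'=O(e^{-jT}\|m\|)=O(e^{-3T/4}).
\]
By the Iwasawa decomposition in $SL_2$, we may write $\kappa\chi_{\theta-j\delta}(z')o=p'o$ with $p'\in P$ within $O(|z'|)$ of the identity. The function $x\mapsto\mc P_{r-r(x)}F^\flat(x)$ is $O(y^{\hv+s})$, and it solves the left-invariant parabolic equation $\Omega=0$ on $\{r(x)<r\}$. By interior estimates, its first right derivatives are $O(y^{\hv+s})$ on $\{r(x)\le r-1\}$. So the bracket in \eqref{diff} is $O(e^{-3T/4})$, on a region of volume $O(e^{T/4})$.

Altogether \eqref{diff} is $O(e^{\lambda T/2s-T/2})$, which tends to zero. This proves (R2) and Theorem~\ref{reg}. \qed

\section{The finite places}

\spoint\label{GK}
From now on $\phi$ is the cusp form of Theorem~\ref{main}, $\lambda$ is its Laplace eigenvalue, $s>\hv$, and $f$ is an arbitrary regularization. For $g\in\hG(\Q)$ put
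\[
\phi_g=\begin{cases}p\cdot\phi&\text{if } g\in p\,\Gamma\text{ with } p\in P^-(\Q),\\0&\text{if } g\notin P^-(\Q)\Gamma .\end{cases}
\]
This is well defined because $P^-(\Z)$ fixes $\phi$. It is nonzero for only countably many cosets $g\Gamma$.

\begin{nprop}
With both sums taken over $u\in U_P(\Q)/U_P(\Z)$,
\[
\sum_u\phi_u=c(s,\phi)\,\phi,\qquad\sum_u\|\phi_u\|=Z(s)\,\|\phi\|,\qquad Z(s):=\prod_{j=1}^\infty\prod_{i=1}^\ell\frac{\zeta(js-d_i)}{\zeta(js+d_i)} .
\]
\end{nprop}

\begin{proof}
Let $q$ be a prime, $\hK_q=\hG(\Z_q)$, and $U^-$ the group opposite to $U$. For $\mu$ in the affine coroot lattice, let $n_\mu$ be the number of cosets modulo $\hK_q$ in $U(\Q_q)\hK_q\cap U^-(\Q_q)q^{-\mu}\hK_q$. The affine Gindikin-Karpelevich formula \cite{BGKP,BKP} is the formal identity\footnote{The first product is Macdonald's correction factor, as in \cite{BFK,BKP}. It is called $H_0^{-1}$ in \cite{BGKP}, whose arXiv version displays this product for $H_0$ instead.}
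\begin{equation}\label{affGK}
\sum_\mu n_\mu\,q^{-\langle\widehat\rho,\mu\rangle}e^{-\mu}=\prod_{j\ge1}\prod_{i=1}^\ell\frac{1-q^{-d_i}e^{-j\cc}}{1-q^{-d_i-1}e^{-j\cc}}\ \prod_{\beta>0}\left(\frac{1-q^{-1}e^{-\beta^\vee}}{1-e^{-\beta^\vee}}\right)^{\operatorname{mult}\beta}.
\end{equation}

Consider the cosets $u\in U_P(\Q_q)/U_P(\Z_q)$ which lie in $P^-(\Q_q)\hK_q$, and write $u\in u^-mz\hK_q$. The formal sum
\[
T_q=\sum_u|z|_q^{-\hv-s}\,[m\,G(\Z_q)]
\]
is left $G(\Z_q)$-invariant. It is therefore a series of spherical Hecke operators with nonnegative coefficients. Decompose $U(\Q_q)/U(\Z_q)$ according to its image in $N(\Q_q)/N(\Z_q)$, and set $e^{-\cc}=q^{-s}$. The left side of \eqref{affGK} becomes the Satake transform of $T_q$ times the Gindikin-Karpelevich sum of $G$. The latter accounts for the roots of $G$ on the right side. Hence $T_q$ acts on $\phi$ by the Euler factor of \eqref{cdef} at $q$. On the constant function it acts by the Euler factor of $Z(s)$, since the adjoint $L$-function of the trivial representation is $\prod_i\prod_{|n|\le d_i}\zeta(s+n)$. As $\max d_i=\hv-1$, the product $Z(s)$ converges.

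It remains to match local and global cosets. By strong approximation in the groups $U_P/V_k$, a family of local cosets $(u_q)$, trivial outside a finite set $S$ of primes, comes from a unique $u\in U_P(\Q)/U_P(\Z)$. If $u\in P^-(\Q)\Gamma$, then its local cosets are almost all trivial and lie in $P^-(\Q_q)\hK_q$. Conversely suppose $u_q\in p_q\hK_q$ with $p_q\in P^-(\Q_q)$ for $q\in S$. Up to the center, the $p_q$ are values of a single word in root elements. Approximating the parameters of this word by elements of $\Z[1/S]$, we find $p\in P^-(\Z[1/S])$ with $p^{-1}p_q\in\hK_q$ for $q\in S$. Then $p^{-1}u\in\Gamma$. So $\sum_u\phi_u=\prod_qT_q\,\phi$, and both formulas follow.
\end{proof}

\section{Convergence of the negative Eisenstein series}

\spoint\label{cells}
We wish to define the sum
\begin{equation}\label{formal}
\sum_{\gamma\in P^-(\Z)\bs\Gamma}\gamma^{-1}_*f_\phi .
\end{equation}
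We treat one cell $\Gamma(w)=\Gamma\cap P^-(\Q)wU(\Q)$ at a time, for $w\in W^P$. Put
\[
H=wUw^{-1},\qquad H_+=H\cap U_P,\qquad H_-=H\cap P^- .
\]
Then $H=H_-H_+$, and $H_-$ is a unipotent group of dimension $\dim N+\ell(w)$. Call $V=V_{\xi,k}$ \emph{deep} for $w$ if $V'=wVw^{-1}$ lies in $U_P$. This holds once $k\ge C(\ell(w)+1)$. In that case each $f_\varphi$ gives a Radon measure on $V'\bs X$.

Write $\gamma\in\Gamma(w)$ as $p^{-1}g$, with $p\in P^-(\Q)$ and $gVg^{-1}\subset U_P$. For instance one can take $g=hw$ with $h\in H(\Q)$. We define $\gamma^{-1}_*f_\phi$ to be the Radon measure $g_*^{-1}f_{p\cdot\phi}$ on $V\bs X$. By (R2) it does not depend on the factorization. Now set
\begin{equation}\label{Ew}
E_{w,V}\ =\sum_{\gamma\in P^-(\Z)\bs\Gamma(w)/V(\Z)}\gamma_*^{-1}f_\phi\ =\sum_{h\in H_-(\Q)\bs H(\Q)/V'(\Z)}(hw)^{-1}_*f_{\phi_h}.
\end{equation}
The sum over $V(\Z)$ in \eqref{formal} has been absorbed into the integral over $V$.

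\begin{nlem}
Let $V=V_{\xi,k}$ be deep for $w$, and let $\mc K\subset\hA\eta(\R)$ be compact. The sum of the variations of the terms of \eqref{Ew} gives $U(\Z)V\bs U\mc Ko$ mass at most $C_{k+\ell(w)}$.
\end{nlem}

\begin{proof}
Let $|f_\varphi|$ denote the variation on $V'\bs X$. By (R2), the measure $\sum_h|f_{\phi_h}|\otimes\delta_h$ on
\[
(V'\bs Hw\mc Ko)\times H(\Q)/H(\Z)
\]
is invariant under the diagonal action of $H_-(\Q)$, which is free. After unfolding, the mass in question is the measure of a fundamental domain for this action.

Let $H^j$ be the filtration of $H$ obtained from the height filtration of $U$. Let $B\subset H_-$ be the product of the sets $\chi_\beta([0,1])$ over the roots of $H_-$, ordered by this filtration, and let $B_{<j}$ be the part of the product outside $H^j$. We claim that every $H_-(\Q)$-orbit on $H\times H(\Q)/H(\Z)$ meets $H_+B\times H_+(\Q)/H_+(\Z)$. Suppose that a pair has been moved into
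\[
H_+B_{<j}H^j\ \times\ H_+(\Q)H^j(\Q)H(\Z).
\]
The group $H^j/H^{j+1}$ is central in $H/H^{j+1}$, and is the direct sum of its parts from $H_+$ and $H_-$. Translate by a rational element of the second part, chosen so that the $H_-$-coordinates of the second member become integers and those of the first lie in $[0,1]$. This replaces $j$ by $j+1$. For large $j$ we have $H^j\subset H_+$, which proves the claim.

The group $V'$ contains some $V_{k'}$ with $k'=O(k+L)$, where $L=\ell(w)+1$. By the claim, (R1), and Proposition~\ref{GK}, the mass is at most
\[
C_{k'}\,Z(s)\,\|\phi\|\int y^{-\hv-s}\,dm\,d^\times y\,dr,
\]
the integral being over the coordinates $(m,y,r)$ of the points of $Bw\mc Ko$. It remains to show that $\|m\|$ and $y^{\pm1}$ are at most $C_L$ at such points.

Let $g=bwa$ with $b\in B$ and $a\in\mc K$. Let $v$ be a unit weight vector in the top degree of a fixed unitary highest weight module of level $n>0$, the top degree being normalized to be zero. Since $U_P$ fixes $v$,
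\[
y^{-n}\|m^{-1}v\|=\|g^{-1}v\|=\|a^{-1}(w^{-1}b^{-1}w)\,w^{-1}v\| .
\]
The vector $w^{-1}v$ lies in the $U$-stable span of the weight spaces of depth $O(L^2)$. On that space $a^{\pm1}$ has norm $e^{O(L^2)}$. The element $w^{-1}bw$ is a product of $O(L)$ elements $\chi_\beta(z)$, with $|z|\le1$ and $\beta>0$ of height $O(L)$. By $\mf{sl}_2$-theory each such $e_\beta$ has norm $L^{O(1)}$ on this space. Hence $\|g^{-1}v\|^{\pm1}\le C_L$. The basic representation now bounds $y^{\pm1}$, and a module whose top degree is the adjoint representation bounds $\|m\|$.
\end{proof}

\spoint\label{vanish}
Thus $E_{w,V}$ is a $U(\Z)$-invariant Radon measure on $V\bs X$. If $F\in\mc C$ is invariant under $U(\Z)$ and $V$, put $E_w(F)=\int_{U(\Z)V\bs X}F\,dE_{w,V}$. Unfolding gives
\begin{equation}\label{unfold}
E_w(F)=\sum_{h\in H_-(\Q)\bs H(\Q)/H(\Z)}\ \int_{\Lambda_hV'\bs X}F((hw)^{-1}x)\,f_{\phi_h}(dx),
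\end{equation}
where $\Lambda_h=H_-(\Q)\cap h\Gamma h^{-1}$. In particular $E_w(F)$ does not depend on the deep subgroup $V$, so it is defined for all $U(\Z)$-invariant $F\in\mc C$.

\begin{nlem}
Let $F\in\mc C$ be $U(\Z)$-invariant. Then $E_w(F)=0$ in each of these cases:
\begin{enumerate}
\item[(a)] $F$ is invariant under a group $V_{\xi,k}$ for which $w$ is negligible;
\item[(b)] $F(ux)=\overline\psi(u)F(x)$ for all $u\in U$, with $\psi$ generic, and $w\ne1$.
\end{enumerate}
\end{nlem}

\begin{proof}
In case (a) let $R=H_-\cap wV_{\xi,k}w^{-1}$ and $\psi_R=1$. In case (b) let $R=H\cap U_P^-$ and $\psi_R(v)=\overline\psi(w^{-1}vw)$. Then $R$ is normal in $H_-$, and $F_h(x)=F((hw)^{-1}x)$ satisfies $F_h(vx)=\psi_R(v)F_h(x)$ for $v\in R$.

Fix a term of \eqref{unfold} with $\phi_h\ne0$. Then $h\Gamma h^{-1}=p\Gamma p^{-1}$ for a polynomial loop $p\in P^-(\Q)$. So for some $n\ge1$ the group $\Lambda_h$ contains $\chi_\beta(n\Z)$ for each root $\beta$ of $H_-$, and $\Lambda=\Lambda_h\cap R$ is a cocompact lattice in $R$. It suffices to show that the push-forward of $F_hf_{\phi_h}$ from $\Lambda V'\bs X$ to $RV'\bs X$ is zero.

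Let $F_0$ be a test function on $RV'\bs X$. Since $R$ acts freely and properly, we may write $F_0(x)=\int_RF_1(v^{-1}x)\,dv$ with $F_1\in C_c(V'\bs X)$. By (R1) and (R2),
\[
\int_{\Lambda V'\bs X}F_0F_h\,df_{\phi_h}=\int_{\Lambda\bs R}\psi_R(v)\,f_{v^{-1}\cdot\phi_h}(F_1F_h)\,dv=f_\varphi(F_1F_h),
\]
where $\varphi=\int_{\Lambda\bs R}\psi_R(v)\,v^{-1}\!\cdot\phi_h\,dv$.

In case (a), $\phi_h$ is a multiple of a rational translate of a cusp form, and the image of $R$ in $M$ has the radical of a maximal parabolic as a normal subgroup. So $\varphi=0$. In case (b), some root $wa_i$ is negative, and it is not a root of $G$ because $w\in W^P$. Its root group lies in $R$, so $\psi_R$ is nontrivial. Since $R$ acts trivially on $\mc E_\lambda$, again $\varphi=0$.
\end{proof}

\spoint\label{function}
By part (a) and \S\ref{negl}, the sum
\[
E^-(F)=\sum_{w\in W^P}E_w(F)
\]
is finite for every $U(\Z)$-invariant $F\in\mc C$. This is our definition of \eqref{formal}. The next theorem shows that it is given by a function, and proves Theorem~\ref{main}(i).

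\begin{nthm}
At depth $k$, the functional $E^-$ is integration against $E^-_k\,dx$, where $E^-_k$ is a smooth function on $U(\Z)V_k\bs X$, homogeneous of degree $\nu$ in $y$, and
\begin{equation}\label{heat}
2s\,\partial_rE^-_k=\Big(\Omega_M+\lambda+2\sum_{n,j}(t^ne_j)^2\Big)E^-_k .
\end{equation}
For $r>0$ the functions $E^-_k$ converge in $L^1(U_P(\Z)\bs U_P)$, locally uniformly in $(m,y,r)$. Their limit $E^-_{\phi,\nu}$ is $\Gamma$-invariant.
\end{nthm}

\begin{proof}
Each term of \eqref{Ew} has the stated homogeneity, and is annihilated by $\Omega+\lambda$ by (R3) and \S\ref{casimir}. So \eqref{heat} holds in the sense of distributions. It is a parabolic equation, and hence $E^-_k$ is smooth. Only elements with $\ell(w)=O(k+1)$ contribute to $E^-_k$, and there are polynomially many of them. By Lemma~\ref{cells}, the $L^1$-norm of $E^-_k$ over any fixed compact set of $(m,y,r)$ is at most $C_k$.

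Expand $E^-_{k+1}$ in a Fourier series along $V_k/V_{k+1}=t^{k+1}\mf g$, which is central in $U_P/V_{k+1}$. The zeroth coefficient is $E^-_k$. The other terms $E_Y$ are indexed by the nonzero $Y$ in the lattice dual to $\mf g_\Z$. Put
\[
\Phi_Y(m,r)=\int_{U_P(\Z)\bs U_P}|E_Y(u\,m\,\eta(r)\,o)|\,du .
\]
On $E_Y$ the terms of \eqref{heat} with $n=k+1$ act by multiplication. Apply Kato's inequality and integrate in $u$, which removes the terms with $n\le k$. This gives, weakly,
\[
2s\,\partial_r\Phi_Y\le\big(\Omega_M+\lambda-8\pi^2e^{2(k+1)r}\|Y\circ\Ad m\|^2\big)\Phi_Y .
\]
Fix a compact set of $(m,r)$ on which $r\ge r_0>0$. On a small neighborhood of it the potential is at least a constant times $e^{kr_0}\|Y\|^2$. By Lemma~\ref{local} of the appendix, on this compact set
\[
\Phi_Y\le C_k\exp\big(-c\,e^{kr_0/2}\,\|Y\|\big)
\]
for some $c>0$. This is summable over $Y\neq0$ and $k$, which proves the convergence.

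For the invariance, fix $i$ and choose $\xi\in\mc A$ with $a_i(\xi)=0$. Right multiplication by $SL_2^{(i)}(\Z)$ preserves the union of the cells containing $w$ and $ww_i$, where $w_i$ is the reflection in $a_i$. If $V_{\xi,k'}$ is deep for these cells, the group permutes the terms of the corresponding sums \eqref{Ew}. Summing over finitely many such unions, we see that the average of $E^-_{\phi,\nu}$ along $V_{\xi,k}$ is $SL_2^{(i)}(\Z)$-invariant for every $k$. These averages converge to $E^-_{\phi,\nu}$ locally in $L^1$ on each slice. So $E^-_{\phi,\nu}$ is invariant almost everywhere under generators of $\Gamma$. Since $U(\Z)\bs\Gamma$ is countable, it can be made strictly invariant by a change on a null set.
\end{proof}

\section{The functional equation}

\spoint
We first prove Theorem~\ref{main}(ii). For the open cell $w=1$ every $V_k$ is deep, and \eqref{Ew} reads
\begin{equation}\label{open}
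E_{1,V_k}=\sum_{u\in U_P(\Q)/V_k(\Z)}u_*^{-1}f_{\phi_u}.
\end{equation}
By Lemma~\ref{vanish}(a) and \S\ref{negl}, the constant term of $E^-_{\phi,\nu}$ along $V_{\xi,0}$ vanishes if $\xi\ne\dd$. For $\xi=\dd$ it is given by \eqref{open} with $k=0$. By (R1) and Proposition~\ref{GK}, it equals
\[
y^\nu\sum_{u\in U_P(\Q)/U_P(\Z)}\phi_u(m)=c(s,\phi)\,y^\nu\phi(m).
\]
Comparing with Lemma~\ref{positive}, we see that $\Theta_{\phi,\nu}=E^-_{\phi,\nu}-c(s,\phi)E_{\phi,\nu}$ is cuspidal.

\spoint
We now prove Theorem~\ref{main}(iii). Choose a generic $\psi$ with $W_\phi\ne0$. Since $Z(s)\to1$ as $s\to\infty$, we can choose $s_0\ge\max(s_1,4\lambda,\hv)$ so that
\begin{equation}\label{s0}
(Z(s)-1)\,\|\phi\|<\|W_\phi\|\qquad\text{for } s>s_0 .
\end{equation}
Let $\mc W(m,r)$ be the $\psi$-coefficient of $E_1^-$ at $m\eta(r)o$. It is defined for all real $r$. For $r>0$ it is the $\psi$-coefficient of $E^-_{\phi,\nu}$, and by Lemma~\ref{positive} also that of $\Theta_{\phi,\nu}$.

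\tpoint{Step 1: The limit $r\to-\infty$.}
By Lemma~\ref{vanish}(b), only the open cell contributes to $\mc W$. The function $\phi^\psi=\sum_{u\in U_P(\Q)/U_P(\Z)}\psi(u)\phi_u$ is $N(\Z)$-invariant, because conjugation by $N(\Z)$ preserves $\psi$. Put
\[
W'(m)=\int_{N(\Z)\bs N}\phi^\psi(nm)\,\overline\psi(n)\,dn .
\]
The coset $u=1$ contributes $W_\phi$. So $\|W'-W_\phi\|\le(Z(s)-1)\|\phi\|$, and $W'\ne0$ by \eqref{s0}. From \eqref{open} and \eqref{fdef} we obtain
\[
\mc W(m,r)=\int\overline\psi\big(m\eta(r)\,u\,\eta(-r)m^{-1}\big)\ \mu_{W'(m\,\cdot)}(du).
\]
By (R1), $\mc W$ is bounded. As $r\to-\infty$ the integrand tends to $1$, so $\mc W(m,r)\to W'(m)$. Hence $\mc W(\cdot,r)\ne0$ for all sufficiently negative $r$.

\tpoint{Step 2: Propagation to all $r$.}
We use the logarithmic convexity argument for backward uniqueness (compare \cite{LM}). Let $\rho$ be the Weyl vector of $G$, and put $v(Y,r)=e^{-\rho(Y)}\mc W(e^Y,r)$ for $Y\in\mf h$. Equation \eqref{heat} becomes the heat equation of the periodic Toda chain:
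\[
2s\,\partial_rv=(\lambda-\|\rho\|^2-\mc H_r)\,v,\qquad\mc H_r=-\Delta_{\mf h}+Q_r,
\]
where
\[
Q_r(Y)=8\pi^2\sum_{i=0}^\ell n_i^2\,e^{2a_i(Y+r\dd)} .
\]
The restrictions of $a_0,\dots,a_\ell$ to $\mf h$ span $\mf h^*$ positively, so $Q_r$ grows exponentially in every direction. Apply Kato's inequality and Lemma~\ref{local} to the bounded function $|\mc W|$. It follows that $v$ decays doubly exponentially in $Y$, locally uniformly in $r$. By interior estimates its derivatives do too. We may therefore differentiate the $L^2(\mf h)$ inner products
\[
I(r)=\langle v,v\rangle\qquad\text{and}\qquad J(r)=\langle\mc H_rv,v\rangle .
\]
Since $0\le\partial_rQ_r\le2Q_r$, the Cauchy-Schwarz inequality gives, wherever $I>0$,
\begin{gather*}
\Big(\frac JI\Big)'=\frac{\langle(\partial_rQ_r)v,v\rangle}{I}-\frac1s\Big(\frac{\|\mc H_rv\|^2}{I}-\frac{J^2}{I^2}\Big)\le2\,\frac JI,\\
(\log I)'=\frac1s\Big(\lambda-\|\rho\|^2-\frac JI\Big).
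\end{gather*}
Start from a value of $r$ with $I>0$. The first inequality bounds $J/I$ on bounded intervals to the right, and the second identity then prevents $I$ from reaching zero. By Step 1, $I(r)>0$ for every real $r$.

Thus on each $X_r$ with $r>0$, both $E^-_{\phi,\nu}$ and $\Theta_{\phi,\nu}$ have a nonzero $\psi$-coefficient. By Lemma~\ref{positive}, $E_{\phi,\nu}$ is a nonzero function whose $\psi$-coefficient vanishes. The two Eisenstein series are therefore linearly independent. This completes the proof of Theorem~\ref{main}. \qed

\appendix
\section{The heat equation with a large potential}

\spoint\label{local}
We used the following standard estimate twice. It takes place on the fixed space $M/K$, so its constants do not depend on the depth.

\begin{nlem}
Let $0<\varepsilon\le1$ and $Q\ge0$. Let $\Phi\ge0$ be continuous on
\[
\mc D=\{(m,r):\operatorname{dist}(m,m_0)\le2\varepsilon,\ |r-r_0|\le2\varepsilon\}\subset M/K\times\R,
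\]
and suppose that $2s\,\partial_r\Phi\le(\Omega_M+\lambda-Q)\Phi$ weakly. Then
\[
\Phi(m_0,r_0)\le C\,e^{-c\sqrt Q}\int_{\mc D}\Phi\,dm\,dr,
\]
where $c,C>0$ depend only on $G$, $s$, $\lambda$, and $\varepsilon$.
\end{nlem}

\begin{proof}
The inequality also holds with $Q=0$. So the mean value inequality for parabolic subsolutions bounds $\Phi$ by $C\int_{\mc D}\Phi$ on the cylinder where $\operatorname{dist}(m,m_0)\le\varepsilon$ and $r_0-\varepsilon\le r\le r_0$. This settles the case of bounded $Q$. For small fixed $\kappa>0$ and all large $Q$, the function
\[
\exp\Big(\kappa\sqrt Q\,\big(\operatorname{dist}(m,m_0)^2+r_0-r-\varepsilon^2\big)\Big)
\]
is a supersolution on this cylinder, and is at least $1$ on its parabolic boundary. The maximum principle gives the lemma with $c=\kappa\varepsilon^2$.
\end{proof}

\end{document}
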